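\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\sfa{{\mathsf a}}
\def\sfn{{\mathsf n}}
\def\SL{{\rm SL}}
\def\Sob{{\rm Sob}}
\def\eps{\varepsilon}

\begin{document}

\title[The discrete fourth moment of $\zeta$]{Divisor sums, pairs of horocycles and the discrete fourth moment of $\zeta$}
\author{Claude}
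\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the fourth moment of the Riemann zeta function over an arbitrary vertical arithmetic progression on the critical line. The leading term is obtained for every progression. All lower order terms are obtained when the step is algebraic, in particular for the sum of $|\zeta(\frac12+in)|^4$, and for almost every step the error term saves a power. The new ingredient is a power-saving bound for the fourth moment twisted by $x^{it}$, uniform in all real $x>0$ which are not very close to a fraction of small height. It is deduced from the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, for all $\alpha>0$ and $\beta\in\R$, the asymptotic behavior of
\[
\cM_{\alpha,\beta}(T):=\sum_{\substack{n\in\Z\\ 0<\alpha n+\beta\le T}}\big|\zeta\big(\tfrac12+i(\alpha n+\beta)\big)\big|^4 .
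\]
The proof rests on the fact that the Fourier transform of $|\zeta(\frac12+it)|^4$ is governed by the correlation of two functions of mean zero on the space of plane lattices, taken along two horocycles which move at different speeds.

The continuous moment was evaluated by Ingham \cite{In}, and with its lower order terms by Heath-Brown \cite{HB}:
\begin{equation}\label{continuous}
\int_0^T|\zeta(\tfrac12+it)|^4dt=\int_0^T\cP_1\Big(\log\frac t{2\pi}\Big)dt+O(T^{7/8+\eps}),
\end{equation}
where $\cP_1$ is a polynomial of degree four with leading coefficient $1/(2\pi^2)$. The integrand oscillates on the scale $1/\log t$, so a fixed progression is too sparse to provide a Riemann sum for it. The usual comparison of a sum with an integral gives only $\cM_{\alpha,\beta}(T)\ll T(\log T)^5$. Good \cite{Go} obtained in 1978 the asymptotic formula for the fourth moment over progressions lying to the right of the critical line. On the line itself the second moment is understood, and it depends on the arithmetic of the number
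\[
\mu:=e^{2\pi/\alpha}.
\]

\begin{theorem}[Li and Radziwi\l\l, {\cite[Theorem 2]{LR}}]
Let $\phi$ be a smooth weight supported in $[1,2]$. As $T\to\infty$,
\[
\sum_n|\zeta(\tfrac12+i(\alpha n+\beta))|^2\phi(\tfrac nT)=(c(\alpha,\beta)+o(1))\int_\R|\zeta(\tfrac12+i(\alpha t+\beta))|^2\phi(\tfrac tT)dt,
\]
with an explicit constant $c(\alpha,\beta)$, equal to $1$ if $\mu^k$ is irrational for all $k\ge1$.
\end{theorem}

Further formulas for this mean square are due to Kobayashi \cite{Ko}. To our knowledge the fourth moment on the critical line has not been evaluated for any progression. The problem is an archimedean counterpart of the fourth moment of Dirichlet $L$-functions to one large modulus, whose complete main term was found by Young \cite{Yo} for prime moduli.

As in \cite{LR}, Poisson summation leads to twisted moments. Here these are
\[
I(x):=\int_\R|\zeta(\tfrac12+it)|^4\,x^{it}\,w(t/T)\,dt,\qquad x=\mu^k,\quad k\in\Z,
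\]
with $w$ smooth and supported in $[1,3]$. Hughes and Young \cite{HY} evaluated $I(a/b)$ for $ab\le T^{2/11-\eps}$. The powers $\mu^k$, however, are arbitrary real numbers, and they have to be treated up to the size $T^2$. We separate them into two classes.

\begin{definition*}
A number $x>0$ is {\bf $(T,\delta)$-resonant} if there are coprime positive integers $a,b$ with $ab\le T^\delta$ and $|\log(xb/a)|\le T^{\delta-1}$.
\end{definition*}

For small $\delta$ the resonant twists are covered by \cite{HY}. All the others turn out to be negligible, whatever their size.

\begin{theorem}\label{twist}
For every $\delta>0$ there exist $\eta>0$ and an integer $B$ such that
\[
I(x)\ll_\delta\|w\|_{C^B}\,T^{1-\eta}
\]
for all $T\ge2$, all smooth $w$ supported in $[1,3]$, and all $x>0$ which are not $(T,\delta)$-resonant.
\end{theorem}

To each reduced fraction $a/b>0$ there corresponds an explicit polynomial $\cP_{a/b}$ of degree four, given by \eqref{defP} below. We write $e(y)=e^{2\pi iy}$. Whenever $\mu^k$ is rational, let $\mu^k=a_k/b_k$ in lowest terms, and set
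\begin{equation}\label{Pab}
\cP_{\alpha,\beta}:=\sum_{k\in\Z,\ \mu^k\in\Q}\frac{e(-k\beta/\alpha)}{\sqrt{a_kb_k}}\;\cP_{a_k/b_k}.
\end{equation}
The series converges geometrically. It reduces to $\cP_1$ for all but countably many $\alpha$. Finally, let $H_\alpha(T)$ be the least value of $ab$ among the reduced fractions $a/b$ for which
\begin{equation}\label{defH}
0<|k\log\mu-\log(a/b)|\le T^{-1/4}\quad\text{for some }k\in\Z.
\end{equation}
One has $H_\alpha(T)\to\infty$ for every $\alpha$. We can now state the asymptotic formula.

\begin{theorem}\label{main}
There is an absolute constant $\eta_0>0$ such that, for all $\alpha>0$, $\beta\in\R$ and $T\ge2$,
\begin{equation}\label{mainformula}
\cM_{\alpha,\beta}(T)=\frac1\alpha\int_0^T\cP_{\alpha,\beta}\Big(\log\frac t{2\pi}\Big)dt+O_\alpha\Big(T^{1-\eta_0}+\frac{T(\log T)^4}{H_\alpha(T)^{1/3}}\Big).
\end{equation}
In particular, as $T\to\infty$:
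\begin{enumerate}
\item[(i)] For every progression, $\cM_{\alpha,\beta}(T)=(C(\alpha,\beta)+o(1))\,T(\log T)^4/(2\pi^2\alpha)$, where
\[
C(\alpha,\beta)=\sum_{k\in\Z,\ \mu^k\in\Q}\frac{\cos(2\pi k\beta/\alpha)}{\sqrt{a_kb_k}}\prod_{p^j\|a_kb_k}\Big(1+j\,\frac{p-1}{p+1}\Big).
\]
\item[(ii)] For almost every $\alpha$, and for every $\alpha$ such that $\mu$ is algebraic, the error in \eqref{mainformula} is $O_\alpha(T^{1-c})$ with $c=c(\alpha)>0$.
\item[(iii)] If $\alpha$ is algebraic, for instance $\alpha=1$, then with $c=c(\alpha)>0$
\[
\cM_{\alpha,\beta}(T)=\frac1\alpha\int_0^T|\zeta(\tfrac12+it)|^4dt+O_\alpha\Big(T\exp\Big(-\frac{c\log T}{\log\log T}\Big)\Big).
\]
\end{enumerate}
\end{theorem}

No rate of convergence in (i) is valid for all $\alpha$ (Remark \ref{norate}), so a Diophantine term in \eqref{mainformula} cannot be avoided. The exponent $\eta_0$ is very small and we do not compute it.

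The deep input is the effective form of Ratner's theorem proved by Lindenstrauss, Mohammadi and Wang \cite{LMW}. The same authors applied it to quadratic forms of signature $(2,2)$ in \cite{LMW2}, making effective a theorem of Eskin, Margulis and Mozes \cite{EMM2}. The form $m_1m_2-xn_1n_2$ underlies our problem as well, but we need an estimate which is uniform in $x$ and in the relative sizes of the four variables. Pairs of horocycles with different speeds were studied by Blomer and Michel \cite{BM}, who related them to shifted convolution sums, and by Burrin \cite{Bu} by means of Ratner's theorem.

The plan of the paper is as follows. In Section \ref{sectE} we write additively twisted divisor sums as values of functions of mean zero on the space of lattices. Section \ref{secthoro} bounds the correlation of two such functions along a pair of horocycles; the outcome is Proposition \ref{correlation}. Theorem \ref{twist} is deduced from it in Section \ref{secttwist}. In Section \ref{sectsum} we add the resonant twists and prove Theorem \ref{main}.

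\section{The map $\cE$ and divisor sums}\label{sectE}

Let $G=\SL_2(\R)$, and let $\cL=G/\SL_2(\Z)$ be the space of lattices of covolume one in $\R^2$, with its invariant probability measure $\nu$. We put
\[
\sfa(S)=\begin{pmatrix}S^{1/2}&0\\0&S^{-1/2}\end{pmatrix},\qquad \sfn(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad\text{so that}\quad \sfn(r)\sfa(S)=\sfa(S)\sfn(r/S).
\]
The height $h(\Lambda)$ of a lattice is the reciprocal of the length of its shortest non-zero vectors. One has $h\ge1/2$. Siegel's formula \cite{Si} states that
\[
\int_\cL\sum_{v\in\Lambda\setminus0}f(v)\,d\nu(\Lambda)=\int_{\R^2}f(v)\,dv
\]
for integrable $f$, and it implies $\nu\{h>Y\}\ll Y^{-2}$.

We fix a basis of the Lie algebra of $G$, acting on functions through the left action of $G$ on $\cL$. For smooth $F$ on $\cL$ set
\[
\cN_j(F):=\max_D\ \sup_{\Lambda}\frac{|DF(\Lambda)|}{h(\Lambda)\log(4h(\Lambda))},
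\]
where $D$ runs over the products of at most $j$ basis elements.

Let $\cS_0$ be the space of Schwartz functions on $\R^2$ with $f(0)=0=\int f$. For $f\in\cS_0$ define
\[
(\cE f)(\lambda,\Lambda):=\lambda\sum_{v\in\Lambda}f(\lambda v)\quad(\lambda>0),\qquad F_f(\Lambda):=\int_0^\infty(\cE f)(\lambda,\Lambda)\frac{d\lambda}\lambda .
\]
This is the rank two version of the summation map $\cE$ of \cite{Co,CC}. As there, the two vanishing conditions allow the Poisson formula to exchange the two ends of the half-line.

\begin{lemma}\label{lemmaE}
Let $f\in\cS_0$.
\begin{enumerate}
\item[(i)] Up to a factor bounded by a Schwartz seminorm of $f$,
\[
(\cE f)(\lambda,\Lambda)\ll h(\Lambda)\big(1+\max(\lambda,\lambda^{-1})/h(\Lambda)\big)^{-2}.
\]
\item[(ii)] The function $F_f$ is smooth, each $\cN_j(F_f)$ is bounded by a Schwartz seminorm of $f$, and $\int F_f\,d\nu=0$.
\end{enumerate}
\end{lemma}

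\begin{proof}
(i) Write $h=h(\Lambda)$. The lattice lies on parallel lines at distance $h$, with spacing $1/h$ on each line. Hence the number of its non-zero vectors of length at most $\rho$ is $\ll h\rho+\rho^2$, and it is zero for $\rho<1/h$. For $\lambda\ge1$, partial summation gives
\[
\lambda\sum_{v\neq0}(1+\lambda|v|)^{-4}\ll\int_{\lambda/h}^\infty\frac{hs+s^2/\lambda}{(1+s)^5}\,ds\ll h\,(1+\lambda/h)^{-2}.
\]
Since $f(0)=0$, this is the required bound. For $\lambda<1$ use the Poisson formula $(\cE f)(\lambda,\Lambda)=(\cE\widehat f\,)(\lambda^{-1},\Lambda^*)$. Here $\widehat f\in\cS_0$, and the dual lattice $\Lambda^*$ is a rotation of $\Lambda$.

(ii) Integrating (i) gives the bound for $\cN_0(F_f)$. The map $g\mapsto f\circ g$ is smooth from $G$ to $\cS_0$, and $F_f(g\Lambda)=F_{f\circ g}(\Lambda)$. So $F_f$ is smooth, and each derivative is of the form $F_{f'}$ with $f'\in\cS_0$ depending continuously on $f$. By Siegel's formula $(\cE f)(\lambda,\cdot)$ has mean zero for each $\lambda$. Fubini's theorem applies by (i), since $h\log(4h)$ is integrable.
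\end{proof}

\begin{proposition}\label{divisor}
Let $J\subset(0,\infty)$ be a compact interval. For each smooth $U$ supported in $J$ there is a smooth function $F[U]$ of mean zero on $\cL$ such that
\begin{equation}\label{divisorsum}
M^{-1/2}\sum_{m\ge1}d(m)\,U(m/M)\,e(mu)=F[U]\big(\sfa(M)\sfn(u)\Z^2\big)
\end{equation}
for all $M>0$ and $u\in\R$, where $d$ is the divisor function. For each $j$ there is $j'$ with $\cN_j(F[U])\ll_{j,J}\|U\|_{C^{j'}}$.
\end{proposition}

\begin{proof}
Fix $\psi\in C_c^\infty(0,\infty)$ with $\int\psi(\lambda)d\lambda/\lambda=1$, and let
\[
f(v_1,v_2):=\int_\R\psi(v_2)U(yv_2)\,e(yv_1)\,dy.
\]
The function $\psi(v_2)U(yv_2)$ is supported in a fixed compact subset of $(0,\infty)^2$. Thus $f\in\cS_0$, and its seminorms are controlled by the $C^{j'}$ norms of $U$. The vectors of $\Lambda=\sfa(M)\sfn(u)\Z^2$ are $(M^{1/2}(k+lu),M^{-1/2}l)$ with $k,l\in\Z$. Poisson summation in $k$ gives
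\[
(\cE f)(\lambda,\Lambda)=M^{-1/2}\sum_{l,l'\ge1}\psi(\lambda lM^{-1/2})\,U(ll'/M)\,e(ll'u).
\]
Integrating against $d\lambda/\lambda$ yields \eqref{divisorsum} with $F[U]=F_f$. The other assertions follow from Lemma \ref{lemmaE}.
\end{proof}

\section{A pair of expanding horocycles}\label{secthoro}

Theorem \ref{twist} becomes stronger as $\delta$ decreases, and it is trivial for bounded $T$. In this section and the next we therefore fix $0<\delta\le1/20$, take $T$ large, and suppose that $x$ is not $(T,\delta)$-resonant. Implied constants may depend on $\delta$ and on an arbitrary $\eps>0$, but not on $x$. We begin with an elementary count, which will be used twice.

\begin{lemma}\label{count}
For $1\le Z\le T^3$,
\[
\sum_{mn\le Z}\frac{d(m)d(n)}{\sqrt{mn}}\Big(1+T\Big|\log\frac m{xn}\Big|\Big)^{-1}\ll T^\eps\big(T^{-\delta/2}+Z^{1/2}T^{-1}\big).
\]
\end{lemma}

\begin{proof}
Use $d(m)d(n)\ll T^\eps$ and write $(m,n)=(ga,gb)$ with $a,b$ coprime. The sum over $g$ costs a factor $\log T$. Consider the reduced fractions in one of the $O(\log T)$ dyadic ranges $Z_1\le ab<2Z_1$. There are at most $4Z_1^2$ of them. If $a/b\ne a'/b'$ are two such fractions, then $ab'$ and $a'b$ are distinct integers, and the smaller one is less than $2Z_1$. So the numbers $\log(a/b)$ are $1/(4Z_1)$-separated.

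The nearest fraction on each side of $x$ contributes at most $T^{-\delta/2}$. This is due to the factor $(ab)^{-1/2}$ if $ab>T^\delta$, and to non-resonance otherwise. The remaining fractions contribute
\[
\ll Z_1^{-1/2}\sum_{j\le4Z_1^2}\frac{Z_1}{Tj}\ll Z^{1/2}T^{-1}\log T.\qedhere
\]
\end{proof}

For the rest of the section let $M,N>0$ satisfy
\begin{equation}\label{range}
M=xN,\qquad 1\le x\le T^{0.95},\qquad T^{1.999}\le MN\le T^{2.001}.
\end{equation}
Put $P=M/T$ and $Q=N/T$. Then
\[
P/Q=x,\qquad T^{-0.001}\le PQ\le T^{0.001},\qquad T^{-0.476}\le P,Q\le T^{0.476}.
\]
The group $G$ acts diagonally on $\cX:=\cL\times\cL$, which carries the measure $\nu\times\nu$ and the metric induced by a right-invariant Riemannian metric on $G\times G$. We study the points
\[
y(r,S)=(\Lambda_1(r,S),\Lambda_2(r,S)):=\sfa(S)\sfn(r)\big(\sfa(P)\Z^2,\sfa(Q)\Z^2\big),\qquad r\in J.
\]
Here $J\subset(0,\infty)$ is a fixed compact interval of integer length, on which the constants may depend. The link with Proposition \ref{divisor} is the identity
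\begin{equation}\label{link}
y(r,T)=\big(\sfa(M)\sfn(rT/M)\Z^2,\ \sfa(N)\sfn(rT/N)\Z^2\big).
\end{equation}

\subsection{The cusp}
The height is not square integrable on $\cL$, so the two lattices cannot be treated separately near the cusp. Non-resonance prevents them from being high at the same time too often.

\begin{lemma}\label{cusp}
Let $h_i(r)=h(\Lambda_i(r,T))$. Then $h_i\le T$ on $J$, and for $1\le Y\le T$
\[
\int_{\{r\in J\,:\,h_1h_2>Y\}}h_1(r)h_2(r)\,dr\ll T^\eps\big(T^{-\delta/2}+Y^{-1}\big).
\]
\end{lemma}

\begin{proof}
The vectors of $\Lambda_1(r,T)$ are $M^{-1/2}(T(rm-kP),m)$ with $k,m\in\Z$. Take a shortest non-zero one; its length is at most $2$. If $m=0$ the length would be at least $M^{1/2}$, so we may assume $m\ge1$. Then $r_1:=kP/m$ satisfies $|r-r_1|\le2M^{1/2}/T\le2T^{-0.26}$. Hence $r_1\asymp1$ and $k\ge1$. Moreover
\[
h_1(r)=\frac{M^{1/2}}m\big(1+T^2(r-r_1)^2\big)^{-1/2}\le\frac{M^{1/2}}m\le T.
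\]
The same holds for $\Lambda_2(r,T)$, with $N$, integers $k',m'\ge1$, and $r_2=k'Q/m'$. Put $l=k'm$ and $l'=km'$. Then
\[
\frac{r_2}{r_1}=\frac l{xl'},\qquad \sqrt{ll'}\asymp\frac{mm'}{\sqrt{PQ}}=\frac{T\,mm'}{\sqrt{MN}}.
\]
In particular $h_1h_2>Y$ forces $ll'\ll T^2/Y^2$. The set of $r$ which give a fixed quadruple $(k,m,k',m')$ contributes
\[
\ll\frac{\sqrt{MN}}{mm'}\int_J\frac{dr}{(1+T|r-r_1|)(1+T|r-r_2|)}\ll\frac{\log T}{\sqrt{ll'}\,(1+T|r_1-r_2|)}.
\]
We have $|r_1-r_2|\asymp|\log(l/(xl'))|$, and each pair $(l,l')$ comes from at most $d(l)d(l')$ quadruples. Lemma \ref{count} completes the proof.
\end{proof}

\subsection{Periodic orbits}
An orbit of $G$ in $\cX$ is periodic if its stabilizers are lattices in $G$. We recall the standard description of these orbits. The orbit of $(g_1\Z^2,g_2\Z^2)$ is periodic exactly when $g_1^{-1}g_2$ commensurates $\SL_2(\Z)$, that is, when
\[
g_1^{-1}g_2=D^{-1/2}\,\mathbf m
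\]
for a primitive integer matrix $\mathbf m=(m_{ij})$ of determinant $D\ge1$. The stabilizer is then conjugate to $\Gamma_0(D)$, so the volume of the orbit is $\gg D$.

\begin{lemma}\label{periodic}
Let $\tau=\min(\delta/2,\,0.001)$, $r\in J$ and $1\le S\le T^{0.49}$. The distance from $y(r,S)$ to any periodic orbit of volume at most $T^\tau$ exceeds $T^{\tau-1}S$.
\end{lemma}

\begin{proof}
Suppose not, and put $\theta=T^{\tau-1}S\le T^{-0.509}$. There are then $g=1+O(\theta)$ in $G$ and a matrix $\mathbf m$ as above, with $D\ll T^\tau$, such that
\[
\big(\sfa(S)\sfn(r)\sfa(P)\big)^{-1}g\;\sfa(S)\sfn(r)\sfa(Q)=D^{-1/2}\,\mathbf m.
\]
Equivalently, the matrix
\[
(c_{ij}):=D^{-1/2}\sfa(P)\,\mathbf m\,\sfa(Q)^{-1}=D^{-1/2}\begin{pmatrix}m_{11}x^{1/2}&m_{12}(PQ)^{1/2}\\ m_{21}(PQ)^{-1/2}&m_{22}x^{-1/2}\end{pmatrix}
\]
satisfies
\[
\sfn(r)\,(c_{ij})\,\sfn(-r)=\sfa(S)^{-1}g\,\sfa(S)=\begin{pmatrix}1+O(\theta)&O(\theta/S)\\O(\theta S)&1+O(\theta)\end{pmatrix}.
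\]
The lower left entry is $c_{21}$. Hence $m_{21}\ll(DPQ)^{1/2}\theta S\ll T^{-0.018}$, and $m_{21}=0$. The other three entries now read
\[
c_{11}=1+O(\theta),\qquad c_{22}=1+O(\theta),\qquad c_{12}+r(c_{22}-c_{11})=O(\theta/S).
\]
Thus $c_{12}\ll\theta$, so $m_{12}\ll(D/PQ)^{1/2}\theta\ll T^{-1/2}$ and $m_{12}=0$. As $r\gg1$, the last relation improves to $c_{22}-c_{11}\ll\theta/S=T^{\tau-1}$. We conclude that $m_{11},m_{22}$ are positive and that
\[
x\,m_{11}/m_{22}=1+O(T^{\tau-1}),\qquad m_{11}m_{22}=D\ll T^\tau .
\]
Since $\tau\le\delta/2$, the number $x$ is resonant, a contradiction.
\end{proof}

\subsection{Equidistribution}
We use the following case of \cite[Theorem 1.1]{LMW}.

\begin{theorem}[Lindenstrauss, Mohammadi and Wang]\label{LMWthm}
There are $A,\kappa>0$ and a Sobolev norm $\Sob$ on $C_c^\infty(\cX)$ with the following property. Let $y\in\cX$, let $R$ be large enough in terms of the injectivity radius at $y$, and let $T'\ge R^A$. Then either
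\[
\Big|\int_0^1\varphi(\sfa(T')\sfn(s)y)\,ds-\int_\cX\varphi\Big|\le\Sob(\varphi)R^{-\kappa}\qquad\text{for all }\varphi\in C_c^\infty(\cX),
\]
or $y$ lies within distance $R^A(\log T')^A/T'$ of a periodic orbit of volume at most $R$.
\end{theorem}

When $x$ is large our starting points $y(r,1)$ are far out in the cusp. We shall apply the theorem only after they have returned to a fixed compact set, where the threshold for $R$ is uniform. The next proof uses the contraction inequality for heights of \cite{EMM}, in a discrete form.

\begin{lemma}\label{return}
There are an absolute constant $c>0$ and a fixed compact set $\Omega\subset\cX$ such that $J$ is, apart from a set of measure $O(T^{-c})$, a disjoint union of intervals $[r,r+1/S)$ with $T^{0.48}\le S\le T^{0.49}$ and $y(r,S)\in\Omega$.
\end{lemma}

\begin{proof}
Let $q\ge2$ be an integer and $g_j=\sfa(q)\sfn(j/q)$ for $0\le j<q$. Let $v=(v_1,v_2)$ be a unit vector. If $|v_2|\le1/2$, then $|g_jv|\ge q^{1/2}/3$. Otherwise $|g_jv|\gg q^{-1/2}(1+|j+qv_1/v_2|)$. In both cases
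\[
\frac1q\sum_j|g_jv|^{-1}\ll q^{-1/2}\log q.
\]
The matrices $g_j^{\pm1}$ have norm at most $2q^{1/2}$. Lattice vectors not collinear with a shortest vector have length at least $h(\Lambda)$. So if $h(\Lambda)\ge2q^{1/2}$, each $g_j$ maps a shortest vector of $\Lambda$ to a shortest vector of $g_j\Lambda$. If $h(\Lambda)<2q^{1/2}$, then $h(g_j\Lambda)\le4q$. Fix $q$ large. The function $\Theta(\Lambda_1,\Lambda_2)=h(\Lambda_1)+h(\Lambda_2)\ge1$ then satisfies
\begin{equation}\label{contraction}
\frac1q\sum_j\Theta(g_jy)\le q^{-0.499}\,\Theta(y)+8q,\qquad q^{-0.499}\le\tfrac14.
\end{equation}

At level $i\ge0$ divide $J$ into intervals $[r,r+q^{-i})$, and attach to each the point $y(r,q^i)$. The points attached to its $q$ subintervals are $g_jy(r,q^i)$. At level $0$ one has $\Theta\ll T^{0.238}$. By \eqref{contraction}, the mean of $\Theta$ at level $i$ is $\ll q^{-0.499i}T^{0.238}+1$. It is therefore bounded at the first level $i_0$ with $q^{i_0}\ge T^{0.48}$.

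The set $\Omega=\{\Theta\le32q\}$ is compact by Mahler's criterion. Outside $\Omega$, the left side of \eqref{contraction} is at most $\Theta(y)/2$. Starting from level $i_0$, keep an interval if its point lies in $\Omega$, and subdivide it otherwise. The integral of the attached values of $\Theta$ over the intervals not yet kept is at least halved at each step. Stop at the last level $i_1$ with $q^{i_1}\le T^{0.49}$. What remains has measure $\ll2^{i_0-i_1}\ll T^{-c}$.
\end{proof}

\begin{proposition}\label{correlation}
There are an absolute integer $j$ and $\eta=\eta(\delta)>0$ such that, under \eqref{range}, for all smooth $F_1,F_2$ of mean zero on $\cL$ and all $W\in C^1(J)$,
\[
\int_JW(r)F_1(\Lambda_1(r,T))F_2(\Lambda_2(r,T))\,dr\ll\|W\|_{C^1}\,\cN_j(F_1)\,\cN_j(F_2)\,T^{-\eta}.
\]
\end{proposition}

\begin{proof}
Let $j$ be the order of $\Sob$, and normalize the three norms to be $1$. Let $Y$ be a small positive power of $T$. Choose a smooth $\chi:\cL\to[0,1]$ equal to $1$ for $h\le Y$ and to $0$ for $h\ge4Y$, with derivatives bounded independently of $Y$. Such a function is obtained by convolving the indicator of $\{h\le2Y\}$ with a fixed bump function on $G$. Put $\varphi=(\chi F_1)\otimes(\chi F_2)$.

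Where $\varphi\ne F_1\otimes F_2$, the product of the two heights exceeds $Y/2$. By Lemma \ref{cusp}, replacing $F_1\otimes F_2$ by $\varphi$ changes the integral by $O(T^\eps(T^{-\delta/2}+Y^{-1}))$. As $F_i$ has mean zero,
\[
\Big|\int\chi F_i\,d\nu\Big|\le\int_{h>Y}h\log(4h)\,d\nu\ll\frac{\log Y}Y,
\]
and so $\int_\cX\varphi\ll Y^{-1}$. On the support of $\varphi$, the heights and the derivatives of $\varphi$ of order at most $j$ are bounded by a power of $Y$. Hence $\sup|\varphi|+\Sob(\varphi)\ll Y^C$ with $C$ absolute.

Let $[r,r+1/S)$ be one of the intervals of Lemma \ref{return}. One has
\[
y(r+s/S,T)=\sfa(T/S)\,\sfn(s)\,y(r,S).
\]
Apply Theorem \ref{LMWthm} at $y(r,S)\in\Omega$, with $T'=T/S$ and $R=T^{\tau/(A+1)}$. For large $T$ we have $T'\ge R^A$, $R\le T^\tau$ and $R^A(\log T')^A\le T^\tau$. Lemma \ref{periodic} thus excludes the second alternative, and the mean of $\varphi(y(\cdot,T))$ over the interval is $O(Y^{-1}+Y^CR^{-\kappa})$. On this interval $W$ varies by $O(T^{-0.48})$. Summing over the intervals and the exceptional set, we bound the original integral by
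\[
\ll T^\eps\big(T^{-\delta/2}+Y^{-1}\big)+Y^C\big(R^{-\kappa}+T^{-0.48}+T^{-c}\big).
\]
It remains to choose the exponent of $Y$, and then $\eps$, small enough.
\end{proof}

\section{The twisted moment $I(x)$}\label{secttwist}

\subsection{The approximate functional equation}
By \cite[Proposition 2.1]{HY} with zero shifts, $|\zeta(\frac12+it)|^4=\cA(t)+O(t^{-10})$ for $t\ge1$, where
\begin{gather*}
\cA(t)=2\sum_{m,n\ge1}\frac{d(m)d(n)}{\sqrt{mn}}\Big(\frac nm\Big)^{it}V_t(mn),\\
V_t(y)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac14+\frac{z+it}2)^2\,\Gamma(\frac14+\frac{z-it}2)^2}{|\Gamma(\frac14+\frac{it}2)|^4}\,(\pi^2y)^{-z}e^{z^2}\frac{dz}z.
\end{gather*}
Stirling's formula and a shift of the contour give the usual bounds
\begin{equation}\label{Vbound}
(y\partial_y)^i(t\partial_t)^jV_t(y)\ll_{i,j,k}(1+y/t^2)^{-k}\qquad(i,j,k\ge0).
\end{equation}
The function $\cA$ is real and smooth. Let $\widetilde I(x)$ be defined like $I(x)$, with $\cA(t)$ in place of $|\zeta(\frac12+it)|^4$. The two differ by $O(T^{-9}\sup|w|)$, and
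\[
\widetilde I(x)=2\sum_{m,n}\frac{d(m)d(n)}{\sqrt{mn}}K(m,n),\qquad K(y,n):=\int\Big(\frac{xn}y\Big)^{it}V_t(yn)\,w(t/T)\,dt.
\]
Integration by parts shows that, for every integer $k\ge0$,
\begin{equation}\label{Kbound}
|K(y,n)|+\frac{|y\partial_yK(y,n)|}T\ll_k\|w\|_{C^k}\,T\Big(1+\frac{yn}{T^2}\Big)^{-k}\Big(1+T\Big|\log\frac y{xn}\Big|\Big)^{-k}.
\end{equation}

Complex conjugation exchanges $x$ and $1/x$, so it suffices to consider $x\ge1$. Suppose that $x\ge T^7$, and take $y=m$ in \eqref{Kbound}. The first bracket is $\gg T\log x$ if $m>x^{1/2}$, and the second is $\gg T\log x$ if $m\le x^{1/2}$. With $k=6$ we obtain
\begin{equation}\label{largex}
\widetilde I(x)\ll\|w\|_{C^6}\,|\log x|^{-2}\qquad\text{for }|\log x|\ge7\log T.
\end{equation}

\subsection{Proof of Theorem \ref{twist}}
Let $x\ge1$ and $\|w\|_{C^B}=1$, with $B$ large. Choose smooth functions $\rho,\rho_1$ with values in $[0,1]$ as follows. The function $\rho$ is supported in $[\frac12,2]$, and $\sum_N\rho(n/N)=1$ for $n\ge1$, where $N=1,2,4,\dots$. The function $\rho_1$ is supported in $[\frac18,8]$ and equals $1$ on $[\frac14,4]$. With $M=xN$, put
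\[
I_N:=\sum_{m,n}\frac{d(m)d(n)}{\sqrt{mn}}\,\rho_1(m/M)\,\rho(n/N)\,K(m,n).
\]
If $\rho(n/N)\neq0$ and $\rho_1(m/M)\ne1$, then $|\log(m/(xn))|\ge\log2$. Hence \eqref{Kbound} gives
\[
\widetilde I(x)=2\sum_{N:\ MN\le T^{2.001}}I_N+O(1).
\]
There are $O(\log T)$ terms, so it is enough to save a power of $T$ in each. We distinguish three cases.

\smallskip
(i) \emph{$MN<T^{1.999}$.} By \eqref{Kbound} and Lemma \ref{count} with $Z=16T^{1.999}$,
\[
I_N\ll T^{1+\eps}\big(T^{-\delta/2}+T^{-0.0005}\big).
\]

\smallskip
(ii) \emph{$x>T^{0.95}$.} Let $\Delta(y)=\sum_{m\le y}d(m)-y(\log y+2\gamma-1)$. Iwaniec and Mozzochi \cite{IM} proved that $\Delta(y)\ll y^{7/22+\eps}$, so $\Delta(y)\ll y^{0.32}$ for $y\ge1$. Fix $n$ and let $g(y)=y^{-1/2}\rho_1(y/M)K(y,n)$. Then
\[
\sum_md(m)g(m)=\int g(y)(\log y+2\gamma)\,dy-\int\Delta(y)g'(y)\,dy.
\]
By \eqref{Kbound}, $\int|g'|\ll TM^{-1/2}$, so the second integral is $O(TM^{-0.18})$. In the first, insert the definition of $K$ and integrate $y^{-it}$ by parts three times in $y$. The result is $O(T^{-2}M^{1/2}\log M)$, which is smaller because $M\le T^{2.001}$. Summing over $n$,
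\[
I_N\ll T^{1+\eps}N^{1/2}M^{-0.18}=T^{1+\eps}(MN)^{0.16}x^{-0.34}\ll T^{1+\eps+0.32016-0.323}\ll T^{0.998}.
\]

\smallskip
(iii) \emph{The remaining case, in which \eqref{range} holds.} Put $u_1=m/M$ and $u_2=n/N$, so that $xn/m=u_2/u_1$. The function
\[
\Psi=\Psi(u_1,u_2):=2\pi\,\frac{u_1-u_2}{\log u_1-\log u_2}=2\pi\int_0^1u_1^su_2^{1-s}ds
\]
is smooth and positive. The substitution $t=Tr\Psi$ turns $(u_2/u_1)^{it}$ exactly into $e(Tr(u_2-u_1))$. Therefore
\[
I_N=\frac T{\sqrt{MN}}\int\sum_{m,n}d(m)d(n)\,\Phi\Big(\frac mM,\frac nN,r\Big)\,e\Big(-\frac{mrT}M\Big)\,e\Big(\frac{nrT}N\Big)\,dr,
\]
where
\[
\Phi(u_1,u_2,r)=\frac{\rho_1(u_1)\rho(u_2)}{\sqrt{u_1u_2}}\;\Psi\;V_{Tr\Psi}(MNu_1u_2)\;w(r\Psi).
\]
Choose an absolute interval $J$ of integer length, containing $[\frac1{16},16]$, such that $\Phi$ is supported in $J^3$. By \eqref{Vbound}, $\|\Phi\|_{C^B}\ll1$.

Let $U_0$ be a real smooth function supported in $J$ and equal to $1$ on $[\frac18,8]$, and let $U_\xi(u)=U_0(u)e(\xi u)$. Fourier inversion in $(u_1,u_2)$ gives
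\[
\Phi(u_1,u_2,r)=\int_{\R^2}W_\xi(r)\,\overline{U_{\xi_1}(u_1)}\,U_{\xi_2}(u_2)\,d\xi,\qquad\|W_\xi\|_{C^1}\ll(1+|\xi|)^{1-B}.
\]
By \eqref{divisorsum} and \eqref{link},
\[
I_N=T\int_{\R^2}\int_JW_\xi(r)\;\overline{F[U_{\xi_1}](\Lambda_1(r,T))}\;F[U_{\xi_2}](\Lambda_2(r,T))\,dr\,d\xi.
\]
Let $j$ be as in Proposition \ref{correlation}. Proposition \ref{divisor} gives $\cN_j(F[U_\xi])\ll(1+|\xi|)^{j'}$ with $j'$ absolute. If $B\ge2j'+4$, Proposition \ref{correlation} yields $I_N\ll T^{1-\eta}$. This proves Theorem \ref{twist}.\qed

\section{Resonant twists and the sum $\cM_{\alpha,\beta}(T)$}\label{sectsum}

From now on $\delta=1/20$. We first describe the main term of \cite{HY}. Let $\sigma_{s,s'}(n)=\sum_{n_1n_2=n}n_1^{-s}n_2^{-s'}$, and let $v_p$ be the $p$-adic valuation. For a reduced fraction $a/b$ and $z=(z_1,\dots,z_4)$ near $0$, set
\begin{gather*}
\cB_{a/b}(z)=\prod_{p\mid ab}\frac{\sum_{j\ge0}\sigma_{z_1,z_2}(p^{j+v_p(a)})\,\sigma_{-z_3,-z_4}(p^{j+v_p(b)})\,p^{-j}}{\sum_{j\ge0}\sigma_{z_1,z_2}(p^{j})\,\sigma_{-z_3,-z_4}(p^{j})\,p^{-j}},\\
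\cZ_{a/b}(z)=\frac{\cB_{a/b}(z)}{\zeta(2+z_1+z_2-z_3-z_4)}\prod_{i=1,2}\ \prod_{j=3,4}\zeta(1+z_i-z_j).
\end{gather*}
The product $\cZ_{a/b}(z)\prod_{i<j}(z_i-z_j)^2$ is holomorphic near $0$. Integrating over the circles $|z_j|=1/200$, define
\begin{equation}\label{defP}
\cP_{a/b}(L):=\frac1{4(2\pi i)^4}\oint\cZ_{a/b}(z)\,e^{L(z_1+z_2-z_3-z_4)/2}\prod_{i<j}(z_i-z_j)^2\prod_{j}\frac{dz_j}{z_j^4}.
\end{equation}
By \cite[Lemma 2.5.1]{CFKRS}, this is the value at zero shifts of the sum of six terms in \cite[Theorem 1.1]{HY}. That theorem thus reads as follows. Let $\omega\ge0$ be smooth and supported in $[T/2,4T]$, with $\omega^{(j)}\ll_jT_0^{-j}$ for all $j\ge0$, where $T^{1/2+\eps}\ll T_0\ll T$. Then, for $ab\le T^{2/11-\eps}$,
\begin{multline}\label{HYformula}
\int|\zeta(\tfrac12+it)|^4\Big(\frac ab\Big)^{it}\omega(t)\,dt\\
=\frac1{\sqrt{ab}}\int\cP_{a/b}\Big(\log\frac t{2\pi}\Big)\omega(t)\,dt+O\big(T^{3/4+\eps}(ab)^{7/8}(T/T_0)^{9/4}\big).
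\end{multline}

\begin{lemma}\label{resonant}
Let $a/b$ be a reduced fraction.
\begin{enumerate}
\item[(i)] $\cP_{a/b}$ is a polynomial of degree four with coefficients $O((ab)^{0.01})$. Its leading coefficient is
\[
\frac1{2\pi^2}\prod_{p^j\|ab}\Big(1+j\,\frac{p-1}{p+1}\Big).
\]
\item[(ii)] Suppose that $ab\le T^\delta$, that $|\log(xb/a)|\le T^{\delta-1}$, and that $w^{(j)}\ll_jT^{\delta j}$ for all $j\ge0$. Then
\[
I(x)=\frac1{\sqrt{ab}}\int\cP_{a/b}\Big(\log\frac t{2\pi}\Big)\Big(\frac{xb}a\Big)^{it}w(t/T)\,dt+O(T^{0.91}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The denominator of the factor of $\cB_{a/b}$ at $p$ equals
\[
\big(1-p^{-2-z_1-z_2+z_3+z_4}\big)\prod_{i=1,2}\ \prod_{j=3,4}\big(1-p^{-1-z_i+z_j}\big)^{-1},
\]
whose modulus is $\asymp1$ on the polydisc. If $p^k\|ab$, the numerator is $\ll(k+1)p^{k/200}$. Hence $\cB_{a/b}\ll(ab)^{0.01}$ there.

The integral \eqref{defP} extracts a Taylor coefficient of total degree $12$. The expansion of $\cZ_{a/b}(z)\prod(z_i-z_j)^2$ begins in degree $8$, with $\cB_{a/b}(0)$ times a form independent of $a/b$. So $\cP_{a/b}$ has degree at most four, and its coefficient of $L^4$ is $\cB_{a/b}(0)$ times that of $\cP_1$. The latter is $1/(2\pi^2)$, by comparison of \eqref{HYformula} with Ingham's theorem. Finally, the factor of $\cB_{a/b}(0)$ at $p^k\|ab$ is
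\[
\frac{\sum_j(j+k+1)(j+1)p^{-j}}{\sum_j(j+1)^2p^{-j}}=1+k\,\frac{p-1}{p+1}.
\]

(ii) The weight $(xb/a)^{it}w(t/T)$ satisfies the derivative bounds with $T_0=T^{1-\delta}$. Its real and imaginary parts become non-negative on adding a constant multiple of $w_0(t/T)$, where $w_0\ge0$ is fixed, supported in $[\frac12,4]$ and equal to $1$ on $[1,3]$. So \eqref{HYformula} applies by linearity. The exponent in the error term is $\frac34+\frac{25}8\delta+\eps<0.91$.
\end{proof}

Note that $a_kb_k\ge\mu^{|k|}$ when $\mu^k$ is rational. By part (i), the series \eqref{Pab} converges.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta<1$ and $B\ge6$ be given by Theorem \ref{twist} for $\delta=1/20$, and put $\eta_1=\min(1/100,\,\eta/(3B))$. Write $t_n=\alpha n+\beta$ and $H=H_\alpha(T)$. Let $T^{1/3}\le T_1\le T$, and let $w$ be supported in $[1,3]$ with $w^{(j)}\ll_jT_1^{\eta_1j}$. We form $I$ and $\widetilde I$ with $T_1$ in place of $T$. Since $e(kt/\alpha)=\mu^{ikt}$, Poisson summation applied to $\cA(t)w(t/T_1)$ gives
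\[
\sum_n|\zeta(\tfrac12+it_n)|^4\,w(t_n/T_1)=\frac1\alpha\sum_{k\in\Z}e(-k\beta/\alpha)\,\widetilde I(\mu^k)+O(1).
\]
By \eqref{largex}, the terms with $\mu^{|k|}\ge T_1^7$ contribute $O(T_1^{6\eta_1})$. In the other $O(\log T_1)$ terms we replace $\widetilde I$ by $I$. They are of three kinds.

If $\mu^k$ is not $(T_1,\delta)$-resonant, Theorem \ref{twist} gives $I(\mu^k)\ll T_1^{1-2\eta/3}$.

If $\mu^k$ is rational with $a_kb_k\le T_1^\delta$, Lemma \ref{resonant} (ii) produces the term of index $k$ in \eqref{Pab}, with an error $O(T_1^{0.91})$. The terms of \eqref{Pab} which do not arise in this way have coefficients $\ll(a_kb_k)^{-0.49}\le T_1^{-\delta/3}\mu^{-|k|/7}$. Adding them costs $O(T_1^{1-\delta/3}(\log T_1)^4)$.

Otherwise $\mu^k$ is resonant with a fraction $a/b\neq\mu^k$. As $T_1^{\delta-1}\le T^{-1/4}$, we have $ab\ge H$. Also $ab\ge\max(a/b,b/a)\gg\mu^{|k|}$. By Lemma \ref{resonant},
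\[
I(\mu^k)\ll T_1(\log T)^4\,H^{-1/3}\mu^{-|k|/7}+T_1^{0.91}.
\]

Summing over $k$, we arrive at
\begin{multline}\label{smooth}
\sum_n|\zeta(\tfrac12+it_n)|^4\,w(t_n/T_1)\\
=\frac1\alpha\int\cP_{\alpha,\beta}\Big(\log\frac t{2\pi}\Big)w(t/T_1)\,dt+O\Big(T_1^{1-\eta_1}+\frac{T_1(\log T)^4}{H^{1/3}}\Big).
\end{multline}
The indicator function of $(\frac65,\frac{12}5]$ lies between two admissible weights $w$ which agree with it outside a set of measure $O(T_1^{-\eta_1})$. By positivity, \eqref{smooth} holds for this indicator, with an additional error $O(T_1^{1-\eta_1}(\log T)^4)$. Sum over the values $T_1=\frac5{12}2^{-i}T\ge T^{1/3}$, $i\ge0$. The remaining points have $t_n\ll T^{1/3}$, and they contribute $O(T^{2/3+\eps})$ by the convexity bound for $\zeta$. This proves \eqref{mainformula} with $\eta_0=\eta_1/2$.

It remains to bound $H_\alpha(T)$ from below. Write $\ell=k\log\mu-\log(a/b)$ for the linear form in \eqref{defH}, and note that $|\ell|\le1$ implies $k\ll_\alpha\log(2ab)$.

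(i) Only finitely many triples $(k,a,b)$ with $|\ell|\le1$ have $ab$ below a given bound. Hence $H_\alpha(T)\to\infty$. The value of $C(\alpha,\beta)$ follows from Lemma \ref{resonant} (i), on pairing $k$ with $-k$.

(ii) Let $\log\mu$ range over a compact subset of $(0,\infty)$. For given $a,b$, the values for which $|\ell|<(ab)^{-2}$ for some $k\ne0$ form a set of measure $\ll(ab)^{-2}\log(2ab)$. This is summable over $a,b$. For $k=0$ and $\ell\neq0$ one has $|\ell|\gg1/(ab)$. By the Borel--Cantelli lemma, for almost every $\alpha$ all non-zero values satisfy $|\ell|\gg_\alpha(ab)^{-2}$. Thus $H_\alpha(T)\gg_\alpha T^{1/8}$.

If $\mu$ is algebraic, then $\mu^kb/a-1$ has bounded degree and logarithmic height $O_\alpha(\log(2ab))$. When it is non-zero, Liouville's inequality gives $|\ell|\gg(2ab)^{-O_\alpha(1)}$. Again $H_\alpha(T)$ exceeds a positive power of $T$.

(iii) If $\alpha$ is algebraic and $k\neq0$, then $\mu^k=(-1)^{-2ik/\alpha}$ is transcendental by the Gelfond--Schneider theorem. So $\cP_{\alpha,\beta}=\cP_1$. As in \cite{LR}, we conclude with a transcendence estimate. Write
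\[
\ell=-\frac{2ik}\alpha\log(-1)-\log\frac ab .
\]
Baker's theorem \cite[Theorem 1]{Ba} implies that a non-zero linear form in $\log(-1)$ and $\log(a/b)$, with algebraic coefficients of bounded degree and height at most $B_0\ge4$, has modulus at least $(B_0\log A_0)^{-O(\log A_0)}$, where $A_0=16ab$. Here we may take $B_0\ll_\alpha(\log A_0)^{O_\alpha(1)}$. Therefore \eqref{defH} forces $\log A_0\,\log\log A_0\gg_\alpha\log T$, whence
\[
\log H_\alpha(T)\gg_\alpha\frac{\log T}{\log\log T}.
\]
Together with \eqref{mainformula} and \eqref{continuous}, this gives (iii).
\end{proof}

\begin{remark}\label{norate}
The convergence in Theorem \ref{main} (i) can be arbitrarily slow. Let $\epsilon(T)>0$ tend to $0$. For $n\ge2$, consider the set of $\alpha$ such that
\begin{equation}\label{slow}
2\pi^2\alpha\,\cM_{\alpha,0}(T)>(1+\epsilon(T))\,T(\log T)^4
\end{equation}
for some $T\ge n$ with $T\notin\alpha\Z$. This set is open. It contains every $\alpha$ for which $\mu$ is rational, since then $C(\alpha,0)>1$, and so it is dense. By Baire's theorem, \eqref{slow} holds for arbitrarily large $T$ when $\alpha$ lies in a dense $G_\delta$ set. For all but countably many of these $\alpha$ one has $C(\alpha,0)=1$.
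\end{remark}

\end{document}
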